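# A dimension-free Lindenstrauss–Varjú theorem, with applications to super-approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lindenstrauss and Varjú bounded the spectral gap of a random walk on $\mathbb F_p^d\rtimes \mathrm{SL}_d(\mathbb F_p)$ in terms of the gap of its linear part, with a constant depending on $d$. We prove their inequality with an explicit absolute constant, in every dimension, over every finite field and every ring $\mathbb Z/m\mathbb Z$. This follows from a general theorem on group extensions whose proof uses no additive combinatorics. The same theorem reduces the super-approximation conjecture, for arbitrary moduli, to $\mathbb Q$-simple groups. In particular, it proves the conjecture over $\mathbb Z$ for all perfect groups whose $\mathbb Q$-simple factors are absolutely almost simple.

## 1. Introduction

Let $\mu$ be a probability measure on a finite group $G$. For a unitary representation $\pi$, put $\pi(\mu)=\sum_g\mu(g)\pi(g)$. The spectral gap in the sense of [LV] is
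$$\delta(G)=1-\max_{\pi\neq1}\|\pi(\mu)\|,$$
where $\pi$ runs over the nontrivial irreducible representations.

If $\mu$ is symmetric, let $\lambda(\pi)$ be the smallest eigenvalue of $1-\pi(\mu)$, and put $\operatorname{gap}(G)=\min_{\pi\ne1}\lambda(\pi)$. By convention the trivial group has gap $2$. Quotients of $G$ always carry the image of $\mu$.

### Previous results

Let $G=\mathbb F_p^d\rtimes H$ with $H=\mathrm{SL}_d(\mathbb F_p)$, and let $\mu$ be uniform on a set $S$ that lies in no coset of a proper subgroup. The main theorem of Lindenstrauss and Varjú [LV] is
$$\delta(G)\ge c(d)\,\min\{\delta(H),\,|S|^{-1}\}.\tag{1}$$

Salehi Golsefidy and Srinivas answered a question of [LV] by proving an analogue for $\mathrm{SL}_2(\mathbb F_p)^2$ [SS1]. They then treated products and nilpotent extensions of quasirandom groups, including perfect algebraic groups over finite fields [SS2]. Building on this, Sabatini [Sa] showed that expansion in a quasirandom group is controlled by expansion in its simple quotients.

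These results rest on the Bourgain–Gamburd method, and their constants depend on the exponent of quasirandomness. For affine groups that exponent tends to $0$ as $d\to\infty$. It is also not bounded below over the rings $\mathbb Z/m\mathbb Z$, even for fixed $d$.

### New results

**Theorem 1.** *Let $d\ge2$, and let $R$ be a finite field or $\mathbb Z/m\mathbb Z$ with $m\ge2$. Put $V=R^d$, $H=\mathrm{SL}_d(R)$ and $G=V\rtimes H$. For any probability measure $\mu$ on $G$, let*
$$\alpha=\max\{\mu(gK): g\in G,\ K\text{ a proper subgroup with }KV=G\}.$$
*Then*
$$\delta(G)\ \ge\ \min\Big\{\frac{\delta(H)}{480},\ \frac9{10}(1-\alpha)\Big\}.\tag{2}$$
*More precisely, with $\kappa=1$ if $R$ is a field and $\kappa=23/24$ otherwise,*
$$\frac1{\delta(G)}\le\max\Big\{\frac{480}{\delta(H)},\ \frac1{\kappa(1-\alpha)}+\frac{11}{\delta(H)}\Big\}.\tag{3}$$

In the setting of (1) we have $1-\alpha\ge1/|S|$. So **(1) holds with $c=1/480$ for all $d$ and $p$.**

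Theorem 1 determines $\delta(G)$ up to an absolute factor for every $\mu$. Indeed, let $gK$ attain $\alpha$ and let $i=[G:K]$. Testing on the vectors $1_{K}-1/i$ and $1_{gK}-1/i$ in $\ell^2(G/K)$ gives
$$\delta(G)\le\min\Big\{\delta(H),\ \frac{i}{i-1}(1-\alpha)\Big\}.$$
Over a field $i=|V|$, so the coefficient of $1/(1-\alpha)$ in (3) is asymptotically sharp as $|V|\to\infty$.

Theorem 1 comes from a statement about arbitrary extensions. Let $N$ be a normal subgroup of $G$, and let $\pi$ be an irreducible representation of $G$. Throughout, $\chi=\operatorname{tr}\pi/\dim\pi$ is the *normalized* character. Put
$$Z=\{v\in N:\pi(v)\text{ is scalar}\},\qquad \Sigma_r(\pi,N)=\sum_{v\in N/Z}|\chi(v)|^r .$$

**Theorem 2.** *Let $G$ be finite, let $\mu$ be symmetric, and suppose that*
$$\gamma:=\min\{\operatorname{gap}(G/N),\ \operatorname{gap}(G/C_G(N))\}>0 .$$
*Let $r\ge2$ be a power of $2$ with $\Sigma_r(\pi,N)\le 21/20$. If*
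$$\lambda(\pi)\le\frac{\gamma}{10\,r\log_2(16r)},$$
*then there is a subgroup $K\le G$ with*
$$KN=G,\qquad K\cap N=Z,\qquad \mu(G\setminus K)\le\tfrac32\, r\,\lambda(\pi).$$

If $N$ is abelian, then $\gamma=\operatorname{gap}(G/N)$.

For direct products we obtain a bound that is linear in the gaps and polynomial in the rank. One of the two factors may be arbitrary.

**Corollary 3.** *Let $H$ be any finite group, $T$ a finite quasisimple group of Lie type of rank $\ell$, and $\mu$ a symmetric probability measure on $G=H\times T$. Let $\beta$ be the minimum of $\mu(G\setminus K)$ over proper subgroups $K$ that project onto $H$. Then, for an absolute constant $c>0$,*
$$\operatorname{gap}(G)\ge\frac{c}{\ell^2\log(2\ell)}\min\{\operatorname{gap}(H),\operatorname{gap}(T),\beta\}.$$

A finitely generated group $\Gamma\le\mathrm{GL}_n(\mathbb Z[1/q_0])$ has *super-approximation* if its reductions modulo all integers coprime to $q_0$ form expanders with respect to a fixed finite generating set. This is conjectured to hold whenever the Zariski closure of $\Gamma$ has perfect identity component; see [SV, Question 2]. Salehi Golsefidy and Varjú [SV] proved the version for square-free moduli. For arbitrary moduli and $q_0=1$, it is known for the following Zariski closures:

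- $\mathrm{SL}_d$, by Bourgain and Varjú [BV];
- simple groups, by He and de Saxcé [HS];
- $\mathrm{SL}_2\times\mathrm{SL}_2$ and $\mathbb G_a^2\rtimes\mathrm{SL}_2$, by Tang and Zhang [TZ];
- $\mathrm{SL}_2^3$, by C. Zhang [Zh].

**Theorem 4.** *Let $\Gamma\le\mathrm{GL}_n(\mathbb Z[1/q_0])$ be finitely generated, with Zariski closure $\mathbf G$, and suppose that $\mathbf G^\circ$ is perfect. Let $\mathbf H_1,\dots,\mathbf H_k$ be the simply connected covers of the $\mathbb Q$-simple factors of the semisimple quotient of $\mathbf G^\circ$.*

*(a) If the finitely generated Zariski-dense subgroups of each $\mathbf H_i(\mathbb Z[1/q_0])$ have super-approximation, then so does $\Gamma$.*

*(b) If $q_0=1$ and each $\mathbf H_i$ is absolutely almost simple, then $\Gamma$ has super-approximation.*

Part (b) covers, for example, all finitely generated Zariski-dense subgroups of $\mathbb Z^d\rtimes\mathrm{SL}_d(\mathbb Z)$ and of $\mathrm{SL}_{d_1}(\mathbb Z)\times\dots\times\mathrm{SL}_{d_k}(\mathbb Z)$. We prove no new $\mathbb Q$-simple case of the conjecture.

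**Method.** We take a matrix coefficient of an almost invariant eigenvector and study its even moments on the cosets of $N$. The use of higher moments is suggested by the $L^4$ argument of [LV]. We show that the coefficient takes no values of intermediate size, so the set where it is large is a subgroup. This last step is in the spirit of Fournier's work on near-equality in Young's inequality [Fo].

The proofs of Theorems 1 and 2 use only elementary representation theory.

## 2. Proof of Theorem 2

Write $\lambda=\lambda(\pi)$ and $\varepsilon=\lambda/\gamma$. The hypothesis gives $\lambda<1$ and
$$(4+\log_2r)\,r\varepsilon\le\tfrac1{10}.\tag{4}$$
Choose a unit vector $w$ with $\pi(\mu)w=(1-\lambda)w$, and put $\phi(g)=\langle\pi(g)w,w\rangle$. Since $\pi(\mu)$ is self-adjoint,
$$\sum_s\mu(s)\phi(sg)=(1-\lambda)\phi(g)\qquad(g\in G).\tag{5}$$

The gaps of the quotients enter as follows. Let $\tau$ be a unitary representation of $G$ that factors through $G/N$ or through $G/C_G(N)$. Let $y_0$ be the $G$-invariant component of a vector $y$. Then, for $k\geq 1$,
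$$\langle\tau(\mu)y,y\rangle\ge(1-\lambda)^k\|y\|^2\quad\Longrightarrow\quad\|y_0\|^2\ge(1-k\varepsilon)\|y\|^2.\tag{6}$$
Indeed, $\gamma\|y-y_0\|^2\le\langle(1-\tau(\mu))y,y\rangle\le k\lambda\|y\|^2$.

### Moments are nearly equal on all cosets

The function $|\phi|$ is constant on cosets of $Z$. For even $k\ge2$, put
$$\psi_k(g)=\sum_{v\in N/Z}|\phi(gv)|^k .$$

**Lemma 5.** *For every $g\in G$, we have $(1-2k\varepsilon)\psi_k(1)\le\psi_k(g)\le\psi_k(1)$.*

*Proof.* Let $\tau=(\pi\otimes\bar\pi)^{\otimes k/2}$ and $u=(w\otimes\bar w)^{\otimes k/2}$, so that $|\phi(g)|^k=\langle\tau(g)u,u\rangle$. Let $y$ be the projection of $u$ to the space of $N$-invariant vectors. That space is a representation of $G/N$, and
$$\psi_k(g)=[N:Z]\,\langle\tau(g)y,y\rangle .$$
This gives the upper bound. By Jensen's inequality and (5),
$$\sum_s\mu(s)\psi_k(s)\ge\sum_{v\in N/Z}\Big|\sum_s\mu(s)\phi(sv)\Big|^k=(1-\lambda)^k\psi_k(1).$$
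So (6) applies to $y$. Hence, for every $g$,
$$\langle\tau(g)y,y\rangle\ge\|y_0\|^2-\|y-y_0\|^2\ge(1-2k\varepsilon)\|y\|^2.\qquad\square$$

### Comparison with the character

**Lemma 6.** *We have $(1-\varepsilon r\log_2r)\,\psi_r(1)\le\Sigma_r(\pi,N)$.*

*Proof.* Unlabelled sums in this proof are over $N$. For a function $f$ on $N$, put $f^s(v)=f(s^{-1}vs)$, and let $\Pi f$ be the uniform average of $f^s$ over $s\in G$. By Schur's lemma, $\Pi\phi=\chi$ on $N$.

Positive definite functions on $N$ are closed under products, averages and complex conjugation, and each has a nonnegative sum. Let $\mathcal C$ be the set of nonnegative positive definite functions on $N$ that are invariant under conjugation by $G$. It is closed under products. It contains $1$, and it contains $|\chi|^j$ and $\Pi(|\phi|^j)$ for even $j$.

For $c\in\mathcal C$, conjugation defines a unitary representation of $G/C_G(N)$ on the weighted space $\ell^2(N,c)$. The projection to its invariant vectors is $\Pi$.

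Fix $c\in\mathcal C$ and an integer $j\ge1$, and consider the operator
$$B=\sum_{v\in N}c(v)|\phi(v)|^{2j-2}\,\overline{\phi(v)}\,\pi(v).$$
For every vector $x$, the number $\langle Bx,x\rangle$ is the sum of a positive definite function. So $B$ is positive semidefinite, and $x\mapsto\langle Bx,x\rangle$ is convex. The $\mu$-average of the vectors $\pi(s)w$ is $(1-\lambda)w$. Convexity therefore gives
$$\sum_s\mu(s)\sum c\,|\phi|^{2j-2}\,\bar\phi\,\phi^s\ \ge\ (1-\lambda)^2\sum c\,|\phi|^{2j}.\tag{7}$$

Put $\theta_j=1-\varepsilon j\log_2j$, which is positive for $j\le r$ by (4). We prove by induction on $j=2,4,8,\dots,r$ that
$$\theta_j\sum c|\phi|^j\le\sum c|\chi|^j\qquad\text{for all }c\in\mathcal C.\tag{8}$$

Inequality (7) with $j=1$ lets us apply (6) to $\phi\in\ell^2(N,c)$, with $k=2$. Since $\Pi\phi=\chi$, this gives (8) for $j=2$.

Now assume (8) for some $j$ with $2\le j<r$. By Hölder's inequality, the left side of (7) is at most
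$$\Big(\sum_s\mu(s)\sum c\,|\phi|^j|\phi^s|^j\Big)^{1/j}\Big(\sum c\,|\phi|^{2j}\Big)^{1-1/j}.$$
Consequently
$$\sum_s\mu(s)\sum c\,|\phi|^j|\phi^s|^j\ge(1-\lambda)^{2j}\sum c\,|\phi|^{2j}.$$
Apply (6) to $|\phi|^j\in\ell^2(N,c)$, and write $\Theta=\Pi(|\phi|^j)\in\mathcal C$. We obtain
$$(1-2j\varepsilon)\sum c|\phi|^{2j}\le\sum c\,\Theta^2.$$
Next use (8) twice, with the weights $c\Theta$ and $c|\chi|^j$:
$$\sum c\,\Theta^2=\sum c\,\Theta|\phi|^j\le\theta_j^{-1}\sum c\,\Theta|\chi|^j=\theta_j^{-1}\sum c|\chi|^j|\phi|^j\le\theta_j^{-2}\sum c|\chi|^{2j}.$$
Since $(1-2j\varepsilon)\theta_j^2\ge\theta_{2j}$, this proves (8) for $2j$.

Finally, take $j=r$ and $c=1$ in (8), and divide by $|Z|$. $\square$

### The subgroup

Put $F=|\phi|^r$. By Lemmas 5 and 6 and by (4), every $g\in G$ satisfies
$$\sum_{v\in N/Z}F(gv)=\psi_r(g)\le\frac{21/20}{1-\varepsilon r\log_2r}\le\frac76 .$$
Since $\psi_{2r}(1)\ge1$, Lemma 5 also gives $\psi_{2r}(g)\ge1-4r\varepsilon$. Therefore
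$$\max_{gN}F\ \ge\ \frac{\psi_{2r}(g)}{\psi_r(g)}\ \ge\ \frac{20}{21}(1-4r\varepsilon)(1-\varepsilon r\log_2r)\ \ge\ \frac67 .$$

Let $K=\{g:F(g)\ge6/7\}$. The last two displays show that $K$ meets every coset of $N$ in exactly one coset of $Z$, and that
$$F(g)\le\frac76-\frac67<\frac13\qquad(g\notin K).\tag{9}$$
In particular $KN=G$. Since $F=1$ on $Z$, we also have $K\cap N=Z$.

With $\tau$ and $u$ as in Lemma 5 for $k=r$, we have $\sqrt{2-2F(g)}=\|\tau(g)u-u\|$. So $\sqrt{1-F}$ is subadditive. For $g,h\in K$ this gives $F(gh)\ge1-4/7>1/3$, and then $gh\in K$ by (9). Thus $K$ is a subgroup.

Finally, (9), Jensen's inequality and (5) give
$$\tfrac23\,\mu(G\setminus K)\le\sum_s\mu(s)(1-F(s))\le1-(1-\lambda)^r\le r\lambda .$$
This proves Theorem 2. $\square$

## 3. Affine groups: proof of Theorem 1

We may assume that $\delta(H)>0$ and $\alpha<1$. Let $\nu=\check\mu*\mu$, where $\check\mu(g)=\mu(g^{-1})$. Let $\lambda=\operatorname{gap}(G)$ and $\gamma=\operatorname{gap}(H)$, both computed for $\nu$. Since $\pi(\nu)=\pi(\mu)^*\pi(\mu)$,
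$$\lambda=1-(1-\delta(G))^2\le2\delta(G),\qquad\gamma=1-(1-\delta(H))^2\ge\delta(H).\tag{10}$$
If $\lambda\ge\gamma/240$, then $\delta(G)\ge\delta(H)/480$, and both (2) and (3) hold.

So assume $\lambda<\gamma/240$, and choose a nontrivial irreducible $\pi$ attaining $\lambda$. It is nontrivial on $V$, because $\lambda<\gamma$.

**Step 1: the character.** By Clifford's theorem, $\chi|_V$ is the average of an $H$-orbit of nontrivial characters of $V$.

If $R$ is a field, there is only one such orbit. Hence $Z=0$ and $\chi(v)=-1/(|V|-1)$ for $v\ne0$. This gives
$$\Sigma_4(\pi,V)=1+(|V|-1)^{-3}\le\tfrac{28}{27}<\tfrac{21}{20}.$$

If $R=\mathbb Z/m\mathbb Z$, the orbit consists of all characters of some exact order $m'>1$ dividing $m$. Then $\chi(v)=\prod_{p^k\|m'}\chi_p(v)$, where
$$\chi_p(v)=\begin{cases}1&\text{if }v\equiv0\pmod{p^k},\\ -1/(p^d-1)&\text{if }v\equiv0\pmod{p^{k-1}}\text{ and } v\not\equiv0\pmod{p^k},\\ 0&\text{otherwise.}\end{cases}$$
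Hence $Z=m'V$, and
$$\Sigma_4(\pi,V)=\prod_{p\mid m'}\big(1+(p^d-1)^{-3}\big)\le\exp\Big(\sum_{n\ge2}(n^2-1)^{-3}\Big)<e^{0.04}<\tfrac{21}{20}.$$
For $v\notin Z$, a positive value of $\chi(v)$ needs at least two negative factors, so it is at most $\frac13\cdot\frac18$.

In both cases $Z\neq V$, the representation $\pi$ is trivial on $Z$, and
$$1-\chi(v)\ge\kappa\qquad(v\in V\setminus Z).\tag{11}$$

**Step 2: the subgroup.** Apply Theorem 2 to $\nu$ with $N=V$ and $r=4$, so that $10r\log_2(16r)=240$. We obtain a proper subgroup $K$ with $KV=G$, $K\cap V=Z$ and
$$\beta:=\nu(G\setminus K)\le6\lambda\le\gamma/40.$$
On the other hand,
$$\beta=1-\sum_{gK\in G/K}\mu(gK)^2\ge1-\alpha>0.$$
If $\alpha\ge1/2$, the sum of squares is at most $\alpha^2+(1-\alpha)^2$, so $\beta\ge2\alpha(1-\alpha)$. Using this bound for $\alpha\ge1/2$ and the previous one for $\alpha<1/2$, we get
$$\frac2\beta\le\frac1{1-\alpha}+2.\tag{12}$$

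**Step 3: the leading term.** Split the energy $\frac12\sum_g\nu(g)\|\pi(g)x-x\|^2$ as $\mathcal E_0(x)+\mathcal E_1(x)$, where $\mathcal E_0$ sums over $g\in K$ and $\mathcal E_1$ over $g\notin K$. Take a unit vector $w$ with $\mathcal E_0(w)+\mathcal E_1(w)=\lambda$. Write $w=w_0+w_1$, where $w_0$ is its $K$-invariant component.

The restriction $\pi|_K$ is a representation of $K/Z\cong H$, so the gap of $H$ applies to $w_1$. In the resulting inequality, the elements outside $K$ contribute at most $2\beta\|w_1\|^2$. Thus
$$\gamma\|w_1\|^2\le\mathcal E_0(w_1)+2\beta\|w_1\|^2.$$
Put $\gamma'=19\gamma/20$. Since $\mathcal E_0(w_1)=\mathcal E_0(w)$, we obtain
$$\|w_1\|^2\le\mathcal E_0(w)/\gamma'.\tag{13}$$

The function $v\mapsto\langle\pi(v)w_0,w_0\rangle$ on $V$ is invariant under conjugation by $K$ and by $V$, hence by $G$. By Schur's lemma it equals $\|w_0\|^2\chi(v)$. Every $g\notin K$ has the form $vk$ with $v\in V\setminus Z$ and $k\in K$. So (11) gives $\mathcal E_1(w_0)\ge\kappa\beta\|w_0\|^2$.

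Since $\sqrt{\mathcal E_1}$ is a seminorm and $\mathcal E_1(w_1)\le2\beta\|w_1\|^2$, it follows that
$$\sqrt{\kappa\beta}\,\|w_0\|\le\sqrt{\mathcal E_1(w)}+\sqrt{2\beta\,\mathcal E_0(w)/\gamma'}.$$
By Cauchy–Schwarz, $\|w_0\|^2\le\big(\frac1{\kappa\beta}+\frac2{\kappa\gamma'}\big)\lambda$. Adding (13) gives
$$\frac1\lambda\le\frac1{\kappa\beta}+\frac{1+2/\kappa}{\gamma'}\le\frac1{\kappa\beta}+\frac4\gamma .$$
Together with (10), (12) and $\delta(H)\le1$, this yields
$$\frac1{\delta(G)}\le\frac2{\kappa\beta}+\frac8{\delta(H)}\le\frac1{\kappa(1-\alpha)}+\frac{11}{\delta(H)},$$
which proves (3).

If $\delta(G)<\delta(H)/480$, then (3) gives
$$\delta(G)\ge\tfrac{469}{480}\,\kappa(1-\alpha)\ge\tfrac9{10}(1-\alpha).$$
This proves (2). $\square$

## 4. Products: proof of Corollary 3

We use the following theorem of Gluck [Gl].

> **(G)** There is an absolute constant $c_0>0$ with the following property. If $T$ is a finite quasisimple group of Lie type over $\mathbb F_q$, and $\chi$ is the normalized character of a nontrivial irreducible representation, then $|\chi(t)|\le q^{-c_0}$ for all noncentral $t\in T$.

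This combines Gluck's two bounds $O(q^{-1/2})$ and $19/20$.

Let $\pi\ne1$ be an irreducible representation of $H\times T$. If $\pi$ is trivial on $T$, then $\lambda(\pi)\ge\operatorname{gap}(H)$.

Otherwise take $N=T$. Then $Z$ is the centre of $T$, and $\Sigma_r(\pi,T)\le1+|T|q^{-c_0r}$. Since $|T|\le q^{O(\ell^2)}$, this is at most $21/20$ for some power of two $r=O(\ell^2)$. Moreover $G/N=H$, and $G/C_G(N)$ is a quotient of $T$. Any subgroup supplied by Theorem 2 is proper and projects onto $H$. Hence
$$\lambda(\pi)\ge\min\Big\{\frac{\min\{\operatorname{gap}(H),\operatorname{gap}(T)\}}{10r\log_2(16r)},\ \frac{2\beta}{3r}\Big\}.\qquad\square$$

## 5. Super-approximation

In this section $p$ runs over the primes not dividing $q_0$. Representations of profinite groups are continuous, and Haar measures are probability measures.

### 5.1 A profinite form of Theorem 2

Let $G$ be profinite, and let $\mu$ be uniform on a finite symmetric multiset $S$ that generates a dense subgroup. Say that $G$ *has a gap* if $\inf_{\pi\ne1}\lambda(\pi)>0$.

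Call a closed normal subgroup $N$ *tame* if there is an $r$ such that $\Sigma_r(\pi,N)\le21/20$ for all irreducible representations $\pi$ of $G$. Since $\Sigma_r$ is nonincreasing in $r$, we may take $r$ to be a power of $2$.

**Lemma 7.** *Suppose that $G$ has finitely many one-dimensional representations and that $N$ is tame. If $G/N$ and $G/C_G(N)$ have a gap, then so does $G$.*

*Proof.* Let $\gamma>0$ be a lower bound for both gaps, and let $\pi\ne1$ be irreducible.

If $Z\ne N$, apply Theorem 2 to the finite group $G/\ker\pi$ and the image of $N$. Any subgroup it supplies is proper, so it misses an element of $S$. Thus
$$\lambda(\pi)\ge\min\Big\{\frac{\gamma}{10r\log_2(16r)},\ \frac2{3r|S|}\Big\}.$$

If $Z=N$ and $\dim\pi\ge2$, we use the standard argument for central extensions (compare [Sa, §5.1]). The representation $\pi\otimes\bar\pi$ factors through $G/N$. Let $w$ be a unit eigenvector for $\lambda(\pi)$. By Jensen's inequality, $w\otimes\bar w$ satisfies the hypothesis of (6) with $k=2$. Its invariant component has squared norm $1/\dim\pi\le1/2$. Hence $\lambda(\pi)\ge\gamma/4$.

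Only finitely many $\pi$ remain, and each has $\lambda(\pi)>0$ by density. $\square$

### 5.2 Fourier transforms of orbits

**Lemma 8.** *Let $\mathbf G\le\mathrm{GL}_n$ be a connected $\mathbb Q$-group, let $G=\prod_pG_p$ be an open subgroup of $\prod_p\mathbf G(\mathbb Z_p)$, and let $\rho:\mathbf G\to\mathrm{GL}(W)$ be a representation defined over $\mathbb Q$. There is an $r$ with the following property.*

*Let $L=\prod_pL_p$, where each $L_p$ is a compact $G_p$-invariant subgroup of $W\otimes\mathbb Q_p$. Let $\xi$ be a character of $L$, and put*
$$f(X)=\int_G\xi(\rho(g)X)\,dg.$$
*Then $L_0=\{X:|f(X)|=1\}$ is a subgroup, $|f|$ is constant on its cosets, and $\sum_{X\in L/L_0}|f(X)|^r\le21/20$.*

*Proof.* Let $E\subset\operatorname{End}(W)$ be the $\mathbb Q$-span of $\rho(\mathbf G(\mathbb Q))-1$. We may assume $E\ne0$. Let $E_p$ be the $\mathbb Z_p$-span of $\rho(G_p)-1$. Both $\mathbf G(\mathbb Q)$ and $G_p$ are Zariski dense, so $E_p$ is a lattice in $E\otimes\mathbb Q_p$. It is stable under left multiplication by $\rho(G_p)$.

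For a character $\ell$ of $E_p$, put
$$I_p(\ell)=\int_{G_p}\ell(\rho(g)-1)\,dg .$$
If $\ell\ne1$, the integrand is continuous and nonconstant, so $|I_p(\ell)|<1$. We claim that there are $C,c>0$, independent of $p$, such that
$$|I_p(\ell)|\le Cp^{-cm}\quad\text{whenever $\ell$ has order }p^m.\tag{14}$$

*The claim implies the lemma.* There are at most $p^{m\dim E}$ characters of order $p^m$. So $\sum_p\sum_{\ell\ne1}|I_p(\ell)|^r$ is finite for large $r$. By dominated convergence it tends to $0$ as $r\to\infty$. Fix $r$ with
$$\prod_p\sum_\ell|I_p(\ell)|^r\le\tfrac{21}{20}.$$
Send $X\in L$ to the character $Y\mapsto\xi(YX)$ of $\prod_pE_p$, and call its components $\ell_{X,p}$. This map is a homomorphism, and $|f(X)|=\prod_p|I_p(\ell_{X,p})|$. Its kernel is therefore $L_0$, and the lemma follows.

*Reduction of (14) to one variable.* The group $\mathbf G$ is unirational over $\mathbb Q$ [Bo, Theorem 18.2]. Take a dominant rational map from an affine space to $\mathbf G$, translated so that some rational point maps to $1$. Passing a polynomial curve through finitely many rational points, we obtain a rational map $x:\mathbb A^1\dashrightarrow\mathbf G$ over $\mathbb Q$ such that $x(0)=1$ and the values $\rho(x(t))-1$ span $E$. Write
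$$\rho(x(t))-1=\frac{A(t)}{D(t)},\qquad B=A'D-AD',$$
with $A\in E[t]$, $D\in\mathbb Q[t]$ and $D(0)=1$. Choose $D$ to be also a common denominator of the entries of $x(t)^{\pm1}$.

The coefficients of $B$ span $E$. Indeed, a linear form that kills them is constant on $\rho(x(t))-1$, and hence zero on it. Fix $b\ge\max\{1,\deg B\}$.

Let $\Lambda$ be the lattice of integer matrices in $E$, for a fixed basis of $W$. For almost all $p$ we have $E_p=\Lambda\otimes\mathbb Z_p$. One inclusion holds because $\rho(G_p)$ is integral. The other follows by taking a basis of $E$ consisting of elements $\rho(g)-1$ with $g\in\mathbf G(\mathbb Q)$.

Hence, for almost all $p$, the following hold with $e_p=0$:

- $A\in E_p[t]$ and $D\in\mathbb Z_p[t]$;
- the set $\Omega_p=\{t\in\mathbb Z_p:D(t)\in\mathbb Z_p^\times\}$ has measure at least $1/2$, and $x(\Omega_p)\subset G_p$;
- the $\mathbb Z_p$-span of the coefficients of $B$ contains $p^{e_p}E_p$.

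For each of the finitely many remaining primes, replace $x(t)$ by $x(p^at)$ with $a$ large. Since $A(0)=0$ and $D(0)=1$, the three properties then hold with some finite $e_p$.

In the integral $I_p(\ell)$, substitute $g\,x(t)$ for $g$ and average over $t\in\Omega_p$. We have
$$\rho(gx(t))-1=(\rho(g)-1)+\rho(g)A(t)/D(t),$$
and the character $Y\mapsto\ell(\rho(g)Y)$ again has order $p^m$. So it suffices to bound, uniformly over surjective linear forms $\omega:E_p\to\mathbb Z_p$, the integral
$$J=\int_{\Omega_p}e^{2\pi i\,h(t)/p^m}\,dt,\qquad h=\omega(A)/D .$$
Here $h'=P/D^2$, where $P=\omega(B)\in\mathbb Z_p[t]$ has degree at most $b$ and has a coefficient of valuation at most $e_p$.

*The case $m\ge2$.* On each coset of $p^{\lceil m/2\rceil}\mathbb Z_p$ in $\Omega_p$, the function $h$ agrees modulo $p^m$ with its linear Taylor polynomial. The coset contributes zero unless $p^{\lfloor m/2\rfloor}$ divides $P(t)$.

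Factoring $P$ over $\overline{\mathbb Q}_p$ gives $|P(t)|_p\ge p^{-e_p}\prod_z|t-z|_p$ for $t\in\mathbb Z_p$. The product is over the roots with $|z|_p\le1$, counted with multiplicity. The set of $t\in\mathbb Z_p$ within distance $\eta$ of a given root has measure at most $\eta$. Thus
$$|J|\le b\,p^{(e_p-\lfloor m/2\rfloor)/b}.$$

*The case $m=1$.* For large $p$, the reduction of $h$ is a nonconstant rational function of bounded degree. Weil's bound for exponential sums with rational functions [We] gives $|J|=O(p^{-1/2})$. The other primes are absorbed into $C$.

This proves (14). $\square$

### 5.3 Proof of Theorem 4

Besides (G), we use the following known results.

* **Finite index** ([AE, Lemma 3.3]; see [HS, §1.3]). If a finite-index subgroup of $\Gamma$ has super-approximation, then so does $\Gamma$.
* **Strong approximation** ([No, Theorem 5.4]). Let $\mathbf G$ be a connected, simply connected, perfect $\mathbb Q$-group. A finitely generated Zariski-dense subgroup of $\mathbf G(\mathbb Z[1/q_0])$ has open closure in $\prod_p\mathbf G(\mathbb Z_p)$.
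* **Kirillov's formula** ([JZ]; [BS, §2]). Let $\mathfrak l$ be a Lie algebra, free of finite rank over $\mathbb Z_p$, with $[\mathfrak l,\mathfrak l]\subset2p\,\mathfrak l$. Every normalized irreducible character of $\exp\mathfrak l$, composed with $\exp$, is the average of a coadjoint orbit of additive characters. For $p=2$ this is asserted only on $2\mathfrak l$.
* **The simple case** ([HS, Théorème 2]). A finitely generated subgroup of $\mathrm{SL}_n(\mathbb Z)$ with absolutely almost simple Zariski closure has super-approximation.

By the last result, (b) follows from (a). We prove (a).

**Reductions.** Let $\iota:\widetilde{\mathbf G}\to\mathbf G^\circ$ be the simply connected cover. The group $\mathbf G^\circ(\mathbb Q)/\iota\widetilde{\mathbf G}(\mathbb Q)$ is abelian of finite exponent, and $\iota$ is proper on $\mathbb Q_p$-points. So some finitely generated subgroup of $\widetilde{\mathbf G}(\mathbb Z[1/q_0])$ maps onto a finite-index subgroup of $\Gamma$. Its closure maps continuously onto the closure of its image. We may therefore assume that
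$$\mathbf G=\mathbf U\rtimes(\mathbf H_1\times\dots\times\mathbf H_k),$$
with $\mathbf U$ unipotent.

By strong approximation, the closure $G$ of $\Gamma$ is open. After passing to a further finite-index subgroup, we may assume that $G=\prod_pG_p$. We may also assume that its image in the semisimple quotient is $H_1\times\dots\times H_k$, where $H_i=\prod_pH_{i,p}$ is open in $\prod_p\mathbf H_i(\mathbb Z_p)$.

Let $\mu$ be uniform on a finite symmetric generating set of $\Gamma$. By hypothesis each $H_i$ has a gap. We must show that $G$ has a gap.

The group $[\Gamma,\Gamma]$ is Zariski dense, because $\mathbf G$ is perfect. Like every subgroup of $\mathrm{GL}_n(\mathbb Q)$, it contains a finitely generated subgroup with the same Zariski closure. So its closure in $G$ is open. Thus $G$ and all its quotients have finitely many one-dimensional representations, as Lemma 7 requires.

**Step 1: the semisimple quotient.** Suppose that $M=H_1\times\dots\times H_{i-1}$ has a gap, and write $H=H_i=\prod_p H_p$. We show that $M\times H$ has a gap.

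Let $\mathfrak h$ be the Lie algebra of $\mathbf H=\mathbf H_i\le\mathrm{GL}_n$. Put
$$L_p=\mathfrak h(\mathbb Q_p)\cap p^{a_p}\mathrm{Mat}_n(\mathbb Z_p),\qquad N=\prod_p\exp L_p.$$
For all large $p$ take $a_p=1$. Then $\exp L_p$ is the kernel of the surjection $H_p\to\mathbf H(\mathbb F_p)$. For the remaining primes, including $2$ if it occurs, take $a_p\ge3$ so large that $\exp(p^{-1}L_p)\subset H_p$.

Then $N$ is normal in $H$. The quotient $H/N$ is the direct product of a fixed finite group and the groups $\mathbf H(\mathbb F_p)$ for large $p$.

*The subgroup $H/N$ is tame in $M\times(H/N)$.* For large $p$, the group $\mathbf H(\mathbb F_p)$ is a direct product of at most $n^2$ quasisimple groups of Lie type in characteristic $p$, each of order at most $p^{n^2}$. The quantity $\Sigma_r$ is multiplicative over direct factors. The fixed finite factor contributes $1+o(1)$ as $r\to\infty$, uniformly in $\pi$. By (G), the other factors contribute at most
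$$\prod_p\big(1+p^{\,n^2-c_0r}\big)^{n^2}=1+o(1).$$
This proves tameness. The two quotients in Lemma 7 are $M$ and a quotient of $H$. Hence $M\times(H/N)$ has a gap.

*The subgroup $N$ is tame in $M\times H$.* Let $\chi$ be a normalized irreducible character of $M\times H$. Apply Clifford's theorem and Kirillov's formula, with $\mathfrak l=L_p$ for odd $p$ and $\mathfrak l=\frac12L_2$ for $p=2$. They give a character $\xi$ of $L=\prod_pL_p$ such that
$$\chi(\exp X)=\int_H\xi(\operatorname{Ad}(h)X)\,dh=:f(X)\qquad(X\in L).$$
The bijection $\exp:L\to N$ preserves Haar measure, and $Z=\{v\in N:|\chi(v)|=1\}$. So
$$\Sigma_r(\pi,N)=\frac{\int_N|\chi|^r}{\operatorname{meas}(Z)}=\frac{\int_L|f|^r}{\operatorname{meas}(L_0)}=\sum_{L/L_0}|f|^r.$$
Tameness follows from Lemma 8. The two quotients in Lemma 7 are now $M\times(H/N)$ and a quotient of $H$. Hence $M\times H$ has a gap.

By induction, $H_1\times\dots\times H_k$ has a gap.

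**Step 2: the unipotent radical.** Let $\mathbf U=\mathbf U_0\supset\mathbf U_1\supset\cdots$ be the derived series, and put
$$U_j=\prod_p\big(G_p\cap\mathbf U_j(\mathbb Q_p)\big).$$
By Step 1, $G/U_0$ has a gap. Suppose that $G/U_j$ has a gap.

The group $\mathbf G$ acts linearly by conjugation on the vector group $W=\mathbf U_j/\mathbf U_{j+1}$. The quotient $U_j/U_{j+1}$ is a product of compact invariant subgroups of the spaces $W\otimes\mathbb Q_p$. By Clifford's theorem, every normalized irreducible character of $G/U_{j+1}$ restricts on $U_j/U_{j+1}$ to a function $f$ as in Lemma 8. So $U_j/U_{j+1}$ is tame in $G/U_{j+1}$.

This subgroup is abelian, so both quotients in Lemma 7 are quotients of $G/U_j$. Hence $G/U_{j+1}$ has a gap. The derived series terminates, so $G$ has a gap. $\square$
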